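# HOW FAR A RANDOM POTENTIAL LOWERS THE PINNING THRESHOLD OF A MARKOV CHAIN

Claude

*Autonomous unpublished manuscript*

A polymer modeled by a Markov chain receives the potential $u+V_i$ when its $i$th monomer is at a site 0, the $V_i$ being i.i.d. and centered. Alexander and Sidoravicius showed that the quenched critical value of $u$ lies strictly below the deterministic one. We find the size of this gap at high temperature, to leading order, with no regularity assumption on the chain. We also determine when the gap is as large as possible, meaning that the quenched and annealed critical points agree. These two points differ at every temperature if and only if two independent copies of the return process meet infinitely often and the return probabilities satisfy $\sum_n K(n)^\theta<\infty$ for some $\theta<1$. This contains a conjecture of Cheliotis and den Hollander. At a fixed temperature we give a necessary and sufficient entropy condition. If the return time has a moment of positive order then, beyond the $L^2$ region, the two points differ exactly when the partition function martingale tends to 0.

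**1. Introduction.** Placing a random potential on a defect line raises two questions.

PROBLEM 1.1. A heteropolymer is attracted to a defect, with a strength that varies from monomer to monomer. By touching the defect at favorable monomers, it can be adsorbed at a mean attraction too weak to hold a homogeneous polymer. How much weaker can the attraction be?

PROBLEM 1.2. An interface lies along a wall containing impurities. Averaging the Gibbs weight over the impurities gives a solvable model, whose pinning threshold is a lower bound for the true one. When is this bound exact?

We work in the setting of Alexander and Sidoravicius [2]. Let $\{X_i\}$ be an irreducible Markov chain with law $P^X$, started from a state 0. We take it to be aperiodic, since otherwise it can be observed at multiples of its period. Let $\{V_i\}$ be i.i.d., nonconstant and of mean 0, with law $\mathbb P$ and expectation $\mathbb E$. A trajectory of length $n$ is reweighted by

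$$\exp\Big(\beta\sum_{i=1}^n(u+V_i)\mathbf 1_{\{X_i=0\}}\Big).\tag{1.1}$$

Let $L_n$ count its returns to 0. The polymer is *pinned* if, for some $\delta>0$, the Gibbs probability of $\{L_n>\delta n\}$ tends to 1 a.s. The threshold in $u$ for pinning is the quenched critical point $u_c^q(\beta)$. The threshold when $V_i\equiv0$ is the deterministic critical point $u_c^d(\beta)$. The annealed critical point is

$$u_c^a(\beta)=u_c^d(\beta)-\lambda(\beta)/\beta,\qquad \lambda(\beta)=\log\mathbb Ee^{\beta V_1}.$$

Let $E_1$ be the first return time and let $a_E$ be the supremum of those $t\ge0$ for which $e^{tE_1}$ is integrable, with $a_E=0$ for a transient chain. Put $\kappa=\sum_{n<\infty}e^{a_En}P^X(E_1=n)$. Throughout, we make the assumption $u_c^d>-\infty$ of [2], which says that $a_E$ and $\kappa$ are finite. Then

$$K(n)=\kappa^{-1}e^{a_En}P^X(E_1=n)$$

is an aperiodic probability law. Its support is infinite, because the chain can avoid 0 for arbitrarily long times and then return. Let $\tau=\{0=\tau_0<\tau_1<\cdots\}$ be the renewal process with increment law $K$, with probability $P$ and expectation $E$. Define

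$$\mu=E\tau_1\in(1,\infty],\qquad U(n)=P(n\in\tau),\qquad D=\sum_{n\ge1}U(n)^2.$$

Thus $D=\infty$ exactly when two independent copies of $\tau$ meet infinitely often.

The main theorem of [2] states that $u_c^q<u_c^d$ when $|V_1|$ has an exponential moment. Much more is known when $K(n)=n^{-1-\alpha}\varphi(n)$ with $\varphi$ slowly varying; see [12] for background. In that case $u_c^q=u_c^a$ for all $\beta$ if $\alpha=0$ [4], and for small $\beta$ if $D<\infty$ [1, 16, 17]. Following [3, 11, 13], Berger and Lacoin [6] proved that $u_c^q>u_c^a$ for all $\beta$ if $D=\infty$. For $\alpha>1$, Berger, Caravenna, Poisat, Sun and Zygouras [5] found the slope of the critical curve at $\beta=0$. Under the weaker assumption

$$\log K(n)/\log n\to-(1+\alpha),\tag{1.2}$$

Cheliotis and den Hollander [9] gave a variational criterion for $u_c^q>u_c^a$. They conjectured that it holds for all $\beta$ when $\alpha>0$ and $D=\infty$.

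Here we return to the arbitrary chains of [2]. Two exponents take the place of $1/(1+\alpha)$. The first is

$$\theta_*=\inf\Big\{\theta>0:\sum_nK(n)^\theta<\infty\Big\}\in[0,1].$$

The second depends on a scale $\ell$. When $\mu<\infty$, put

$$r_j(\ell)=\ell\,P\big(j\ell\le\tau_1<(j+1)\ell\big),\qquad \theta(\ell)=\inf\Big\{\theta>0:\sum_{j\ge1}r_j(\ell)^\theta\le1\Big\}.$$

The role of $\theta(\ell)$ can be seen heuristically. In units of $\ell=\beta^{-2}$, the logarithm of the partition function resembles a Brownian motion with drift, and a jump across $j$ units is available with weight $r_j$. When the drift is negative, the best gain from a stretch of disorder exceeds $v$ with probability about $v^{-\theta}$, for some $\theta$ depending on $u$. The jump across $j$ units pays for itself with probability about $r_j^\theta$. Pinning should therefore begin when $\sum_j r_j^\theta$ passes 1. Our main result confirms this.

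THEOREM 1.3. *We have $u_c^q(\beta)<u_c^d(\beta)$ for all $\beta>0$. If $\sigma^2=\mathbb EV_1^2<\infty$ and $\lambda(t)<\infty$ for some $t>0$, then as $\beta\to0$,*

$$u_c^d(\beta)-u_c^q(\beta)=\frac{\sigma^2\beta}{2}\left(1-\frac{1-\theta(\lceil\beta^{-2}\rceil)}{\mu}+o(1)\right),\tag{1.3}$$

*where the fraction with denominator $\mu$ is read as 0 if $\mu=\infty$.*

If $\mu<\infty$ and (1.2) holds, then $\theta(\ell)\to1/(1+\alpha)$, and (1.3) is the formula of [5]. In general $\limsup\theta(\ell)\le1/2$, so the limit points of the bracket in (1.3) lie in $[1-1/\mu,\,1-1/(2\mu)]$. Example 6.1 shows that a single chain can have both endpoints as limit points. In particular, the critical curve need not have a slope at 0.

We turn to Problem 1.2. When $\lambda(\beta)<\infty$, put

$$\xi_i=e^{\beta V_i-\lambda(\beta)},\qquad \chi=\chi(\beta)=\operatorname{Var}\xi_1\in(0,\infty].$$

THEOREM 1.4. *Suppose $\lambda(\beta)<\infty$.*

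(i) *If $\theta_*=1$ or $\chi D\le1$, then $u_c^q(\beta)=u_c^a(\beta)$.*

(ii) *If $\theta_*<1$ and $D=\infty$, then $u_c^q(\beta)>u_c^a(\beta)$.*

Since $\chi(\beta)\to0$ as $\beta\to0$, the two points differ for all small $\beta$ *if and only if* $\theta_*<1$ and $D=\infty$. Under (1.2) we have $\theta_*=1/(1+\alpha)$, so (ii) proves the conjecture of [9]. The condition $D=\infty$ alone is not sufficient, by Example 6.2.

To treat each temperature separately, define

$$M_n=E\prod_{i\in\tau\cap[1,n]}\xi_i,\qquad w_k(x)=E[\xi_{\tau_1}\cdots\xi_{\tau_k};\tau_k=x],\qquad \mathcal E_k=\sum_x\mathbb E[w_k(x)\log w_k(x)].$$

The martingale $M_n$ has a limit $M_\infty$. By the zero–one law, this limit is either a.s. positive or a.s. zero.

THEOREM 1.5. *Suppose $\lambda(\beta)<\infty$.*

(i) *We have $u_c^q(\beta)>u_c^a(\beta)$ if and only if $\theta_*<1$ and $\mathcal E_k>0$ for some $k$.*

(ii) *Suppose that $\theta_*<1$ and that, for some $A<\infty$,*

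$$\max_xP(\tau_k=x)\ge k^{-A}\qquad\text{for infinitely many }k.\tag{1.4}$$

*Then $u_c^q(\beta)>u_c^a(\beta)$ if and only if $\chi D>1$ and $M_\infty=0$ a.s.*

The hypotheses of (ii) hold whenever $E\tau_1^\eta<\infty$ for some $\eta\in(0,1]$. Indeed, Hölder's inequality gives $\theta_*\le1/(1+\eta)$, and Markov's inequality gives $P(\tau_k\le Ck^{1/\eta})\ge1/2$.

Part (i) is a counterpart, for arbitrary chains, of the criterion in [9]. For regularly varying $K$, Lacoin [16] proved that $M_\infty>0$ implies $u_c^q=u_c^a$. To our knowledge the converse in (ii) is new even in that case. It is the pinning analog of a theorem of Junk and Lacoin [14, 15] on directed polymers in a bulk environment, and we follow their overall strategy. We replace their localization step by a short second moment argument, which needs only $\lambda(\beta)<\infty$. We replace their moment assumption on the walk by an entropy estimate.

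We do not know whether (1.4) can be dropped from the description of the threshold temperature given by (ii). Also, for regularly varying $K$ with $\mu=\infty$, finer estimates of the $o(\beta)$ difference $u_c^q-u_c^a$ are known [3, 6, 8]. We do not improve those.

**2. Reduction to the renewal process.** Let $\mathcal F_n=\sigma(V_1,\dots,V_n)$. For a function $Y$ of the disorder, $Y^{(x)}$ denotes the same function of $(V_{x+i})_{i\ge1}$. Put

$$Z_n=Z_n(h)=E\Big[\exp\Big(\sum_{i\in\tau\cap[1,n]}(\beta V_i+h)\Big);\,n\in\tau\Big],\qquad Z_0=1.$$

We have $Z_{x+n}\ge Z_xZ_n^{(x)}$, and $Z_n>0$ for large $n$. Kingman's theorem gives

$$F(h):=\lim_n n^{-1}\log Z_n=\sup_n n^{-1}\mathbb E\log Z_n\qquad\text{a.s.}$$

We use two consequences:

$$\mathbb E\log Z_T>0\text{ for a bounded stopping time }T\ge1\quad\Longrightarrow\quad F(h)>0,\tag{2.1}$$

$$\sup_n\mathbb EZ_n^\theta<\infty\text{ for some }\theta>0\quad\Longrightarrow\quad F(h)\le0.\tag{2.2}$$

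For (2.1), iterate $T$ and apply the law of large numbers. For (2.2), use Jensen's inequality. Define the gap

$$\Gamma(\beta)=\beta\big(u_c^d(\beta)-u_c^q(\beta)\big).$$

LEMMA 2.1. $\Gamma(\beta)=-\inf\{h:F(h)>0\}$.

PROOF. Put $h=\beta u+\log\kappa$ and $G(n)=e^{a_En}P^X(E_1>n)$, so that $\limsup n^{-1}\log G(n)=0$. Splitting at the last visit to 0 shows that $e^{a_En}$ times the partition function of (1.1) equals

$$\sum_{m\le n}Z_m(h)G(n-m).$$

Suppose $F(h)>0$. The sum is at least $e^{nF(h)+o(n)}$. For any $A>0$, trajectories with $L_n\le\delta n$ contribute at most

$$\exp\Big(A\delta n+\sum_{i\le n}(\beta V_i+h-A)^++o(n)\Big).$$

Taking $A$ large and then $\delta$ small shows that the polymer is pinned.

Suppose instead that $F(h')\le0$ for some $h'>h$. Trajectories with $L_n>\delta n$ contribute at most $e^{-(h'-h)\delta n+o(n)}$. The term $m=0$ is $e^{o(n)}$ along a subsequence, so the polymer is not pinned.

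When $V_i\equiv0$, we have $F(h)>0$ if and only if $h>0$. Hence $\beta u_c^d=-\log\kappa$, and the lemma follows. $\square$

Since $\mathbb EZ_n(-\lambda)=U(n)\le1$, we have $\Gamma\le\lambda$. Equality means that $u_c^q=u_c^a$. The function $\beta\mapsto\mathbb E\log Z_n$ is convex and, by Jensen's inequality, minimal at 0. Hence $\Gamma$ is nondecreasing.

For $Y\ge0$ we write $\|Y\|_\theta=(\mathbb EY^\theta)^{1/\theta}$ and $\|Y\|_0=\exp\mathbb E\log Y$. The geometric mean $\|\cdot\|_0$ is multiplicative and superadditive.

**3. Lower bounds on the gap.** The argument of [2] conditions on every second return. We begin by conditioning on every $m$th return. Let $S_m=\sum_{j\le m}V_{\tau_j}$.

LEMMA 3.1. *For every $m\ge1$,*

$$\Gamma(\beta)\ge\frac1m\sum_xP(\tau_m=x)\,\mathbb E\log E[e^{\beta S_m}\mid\tau_m=x].\tag{3.1}$$

*All terms are nonnegative, and the sum is positive for $m=2$.*

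PROOF. Jensen's inequality gives nonnegativity. It is strict for $m=2$ and $x=d+d'$, where $d\ne d'$ lie in the support of $K$, because $\mathbb P(V_d\ne V_{d'})>0$.

Suppose $-h$ is smaller than the right side of (3.1), and put

$$q(x)=e^{hm}\big\|E[e^{\beta S_m};\tau_m=x]\big\|_0.$$

By Jensen's inequality, $\sum_{x\le x_0}q(x)>1$ for some $x_0$. Keeping only paths with $jm$ steps gives $\|Z_n\|_0\ge q^{*j}(n)$. The sum of $q^{*j}(n)$ over $n\le jx_0$ grows exponentially in $j$. So $\|Z_n\|_0>1$ for some $n$, and $F(h)>0$. $\square$

LEMMA 3.2. *If $\sigma^2<\infty$, then $\liminf_{\beta\to0}\Gamma(\beta)/\beta^2\ge\frac{\sigma^2}2(1-1/\mu)$.*

PROOF. Let $\pi(n)=P(n\in\{\tau_1,\dots,\tau_m\}\mid\tau_m)$ and $R_m=E\sum_n\pi(n)^2$. Subtract the centered variable $\beta E[S_m\mid\tau_m=x]$ from the logarithm in (3.1). The difference is nonnegative, and it equals $\frac12\beta^2\operatorname{Var}(S_m\mid\tau_m=x)+o(\beta^2)$. Fatou's lemma gives

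$$\liminf_{\beta\to0}\frac{\Gamma(\beta)}{\beta^2}\ge\frac{\sigma^2}{2m}E\sum_n\pi(n)(1-\pi(n))=\frac{\sigma^2}2\Big(1-\frac{R_m}m\Big).$$

It remains to show that $\limsup R_m/m\le1/\mu$.

Fix $d$ with $K(d)>0$, and let $\varepsilon_j$ be the $\ell^1$ distance between the laws of $\tau_{j+1}$ and $\tau_j+d$. The numbers of increments different from $d$ in these two sums are binomial, with $j+1$ and $j$ trials. When these numbers agree, the sums have the same conditional law. Therefore $\varepsilon_j\to0$.

Put $\nu(n,y)=\sum_{j=1}^mP(\tau_j=n)P(\tau_{m-j}=y)$. Comparing term $j+1$ of $\nu(n+d,y-d)$ with term $j$ of $\nu(n,y)$, we get

$$E\sum_n|\pi(n+d)-\pi(n)|=\sum_{n,y}|\nu(n+d,y-d)-\nu(n,y)|\le2+2\sum_{j<m}\varepsilon_j=o(m).$$

For fixed $l$ we may thus replace $\pi(n)$ in $R_m$ by $l^{-1}\sum_{0\le i<l}\pi(n+id)$, at a cost of $o(m)$. Conditional Jensen's inequality and the renewal property then give

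$$R_m\le o(m)+\frac m{l^2}\sum_{0\le i,i'<l}U(|i-i'|d).$$

Let $m\to\infty$ and then $l\to\infty$, using the renewal theorem $U(n)\to1/\mu$. $\square$

The next lemma is a version of the rare stretch strategy of [7] that needs no regularity of $K$.

LEMMA 3.3. *Let $0<\theta<\theta'\le1$, $v>1$, $t\in\mathbb N$ and $C\ge0$. There is $A<\infty$, depending only on these numbers, such that $F(h)>0$ whenever the following hold for some integer $\ell\ge1$.*

(a) $\mathbb P(Z_{t\ell}\ge v)\ge v^{-\theta}$.

(b) *There are numbers $s_j\in[0,1]$, $j\ge1$, with $\sum_js_j^{\theta'}\ge A$. Whenever $s_j>0$, there is a variable $0<Y_j\le Z_{j\ell}$ with $\mathbb E\log Y_j\ge\log s_j-C$, which depends only on the $V_i$ with $i\le\ell$ or $(j-3)\ell<i\le j\ell$.*

PROOF. Fix $\theta<\theta_1<\theta_2<\theta'$. The constants $c_i>0$ below depend only on the numbers in the statement. Let $N_k=\#\{j:s_j\ge e^{-k}\}$. Since $A\le\sum_{k\ge1}N_ke^{-\theta'(k-1)}$, there is $k\ge1$ with $N_k\ge c_1Ae^{\theta_2k}$. Put

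$$b=\Big\lceil\frac{\theta_1(k+C)}{\theta\log v}\Big\rceil.$$

Choose indices $j_0<\dots<j_N$ with $s_{j_i}\ge e^{-k}$, with spacing at least $bt+3$, and with $N+1\ge c_1Ae^{\theta_2k}/(bt+3)$.

Call $i<N$ *good* if each of the $b$ consecutive intervals of length $t\ell$ following $j_i\ell$ has partition function at least $v$. These events are independent, and each has probability at least $v^{-\theta b}\ge c_2e^{-\theta_1k}$. The probability $p$ that no index is good is therefore at most $e^{1-c_3A}$.

Let $T=(j_i+bt)\ell$ for the first good $i$, and let $T=j_N\ell$ if there is none. This is a bounded stopping time. By the spacing, the variables $Y_{j_i}$ are independent of the set of good indices. Hence

$$\mathbb E\log Z_T\ge-(k+C)+(1-p)\,b\log v\ge(k+C)\big((1-p)\theta_1/\theta-1\big).$$

This is positive for large $A$, and (2.1) applies. $\square$

COROLLARY 3.4. *If $\theta_*=1$ and $\lambda(\beta)<\infty$, then $\Gamma(\beta)=\lambda(\beta)$.*

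PROOF. Let $h>-\lambda$. Then $\mathbb EZ_n>1$ for some $n$, so $\mathbb EZ_n^{\theta_0}>1$ for some $\theta_0<1$. By supermultiplicativity, $\mathbb EZ_{jn}^{\theta_0}\to\infty$. Fix $\theta_0<\theta<\theta'<1$. The bound $\mathbb P(Z_t\ge v)\le v^{-\theta}$ cannot hold for all $t$ and all $v>1$. So (a) holds with $\ell=1$ for some $t$ and $v$. For (b), take $Y_j=K(j)e^{\beta V_j+h}$, $s_j=K(j)$ and $C=|h|$. Then $\sum_js_j^{\theta'}=\infty$. $\square$

**4. Proof of Theorem 1.3.** Strict inequality follows from Lemma 3.1. Under the additional hypotheses, dominated convergence gives $\lambda(\beta)\sim\sigma^2\beta^2/2$ and

$$(\xi_1-1)/\beta\to V_1\quad\text{in }L^2.\tag{4.1}$$

When $\mu=\infty$, (1.3) follows from Lemma 3.2 and $\Gamma\le\lambda$. Assume now that $\mu<\infty$, and put

$$\ell=\lceil\beta^{-2}\rceil,\qquad s=\sigma/\mu,\qquad c_\theta=(1-\theta)\mu s^2/2,\qquad y_i=1+(\xi_i-1)/\mu.$$

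We have $\sum_jjr_j\le E[\tau_1;\tau_1\ge\ell]\to0$. Hölder's inequality then gives $\sum_jr_j^\theta\to0$ for $\theta>1/2$. We may pass to a sequence $\beta\to0$ along which $\theta(\ell)\to\theta_0\in[0,1/2]$. Since $\max_jr_j\to0$,

$$\sum_jr_j^\theta\to0\quad(\theta>\theta_0),\qquad\qquad\sum_jr_j^\theta\to\infty\quad(0<\theta<\theta_0).\tag{4.2}$$

We must show that $\Gamma=\lambda-c_{\theta_0}\beta^2+o(\beta^2)$. We take $h=-\lambda+c\beta^2$ throughout.

*Lower bound.* If $\theta_0=0$, use Lemma 3.2. Otherwise fix $0<\theta<\theta'<\theta_0$ and $c>c_\theta$. It suffices to verify Lemma 3.3 with $v,t,C$ independent of $\beta$.

For (a), we derive the lognormal limit mentioned in [5]. Fix $t\in\mathbb N$, and let $n=t\ell$ and $Y=\prod_{i\le n}y_i$. Let $\tau'$ be an independent copy of $\tau$, and let $|\cdot|$ count points in $[1,n]$. The renewal $\tau\cap\tau'$ has mean increment $\mu^2$, and $\chi\sim\sigma^2\beta^2$. The law of large numbers, the renewal theorem and bounded convergence give

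$$\begin{aligned}
\mathbb EZ_n^2&=E\big[e^{c\beta^2(|\tau|+|\tau'|)}(1+\chi)^{|\tau\cap\tau'|};\,n\in\tau\cap\tau'\big]\to\mu^{-2}e^{2ct/\mu+s^2t},\\
\mathbb EZ_nY&=E\big[e^{c\beta^2|\tau|}(1+\chi/\mu)^{|\tau|};\,n\in\tau\big]\to\mu^{-1}e^{ct/\mu+s^2t},\\
\mathbb EY^2&=(1+\chi/\mu^2)^n\to e^{s^2t}.
\end{aligned}$$

Thus $Z_n-\mu^{-1}e^{ct/\mu}Y\to0$ in $L^2$. By (4.1) and the central limit theorem applied to $\log Y$, the variable $\log Z_n$ is asymptotically normal. Its limiting variance is $s^2t$ and its limiting mean is $\gamma t-\log\mu$, where $\gamma=c/\mu-s^2/2$.

Our choice of $c$ says that $\gamma+\theta s^2/2>0$. Take $v=e^{(\gamma+\theta s^2)t}>1$. The Gaussian tail estimate gives

$$\lim_{\beta\to0}v^\theta\,\mathbb P(Z_n\ge v)=\exp\big(\theta(\gamma+\theta s^2/2)t+o(t)\big)\qquad\text{as }t\to\infty.$$

So (a) holds for a fixed large $t$ and all small $\beta$.

For (b), let $j\ge1$. Consider the paths that visit a point of $[\ell/2,\ell]$, make from there a jump of length in $[j\ell,(j+1)\ell)$, and later visit $(j+3)\ell$. Let $Y_{j+3}$ be their contribution to $Z_{(j+3)\ell}$. It depends only on the permitted sites.

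For large $\ell$, we have $U(m)\ge1/(2\mu)$ for all $m\ge\ell/2$, so these paths have probability at least $r_j/(8\mu^2)$. Each has at most $4\ell$ contacts. By Jensen's inequality,

$$\mathbb E\log Y_{j+3}\ge\log r_j-\log(8\mu^2)-4\ell|h|.$$

Since $\ell|h|$ is bounded, (4.2) gives (b) with $s_{j+3}=r_j$ and $s_1=s_2=s_3=0$. Hence $\Gamma\ge\lambda-c\beta^2$ for small $\beta$ in our sequence.

*Upper bound.* We use fractional moments and a change of measure, as in [5, 11], but cut the path only at its long jumps. Fix $\theta\in(\theta_0,1)$ and $c<c_\theta$. Put $\gamma_1=(1-\theta)s^2/2$, and choose $\gamma_2$ with $\gamma_1<\gamma_2<2\gamma_1-c/\mu$. Let $g_i=y_i^{\theta-1}/\mathbb Ey_i^{\theta-1}$.

Since $y_i\ge1-1/\mu>0$, Taylor's formula and (4.1) give

$$\mathbb Ey_1^q=1+\tfrac12q(q-1)s^2\beta^2+o(\beta^2)\qquad(q\le1).$$

It follows that

$$\big(\mathbb Eg_1^{-\theta/(1-\theta)}\big)^{1-\theta}=e^{(\theta\gamma_1+o(1))\beta^2}.$$

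In the same way,

$$\rho:=e^{c\beta^2}\mathbb E[g_1\xi_1]=1-(2\mu\gamma_1-c+o(1))\beta^2.$$

By dominated convergence, $\sum_{n<2\ell}K(n)(e^{\gamma_2n/\ell}-1)=(\gamma_2\mu+o(1))/\ell$. So for small $\beta$ we have $\rho\le1$ and

$$\rho\sum_{n<2\ell}K(n)e^{\gamma_2n/\ell}\le1.\tag{4.3}$$

Call a jump *long* if its length is at least $2\ell$. Give each contact the weight $\rho$. By (4.3), the paths from 0 to $n$ with no long jump have total weight at most $e^{-\gamma_2n/\ell}$.

Divide time into blocks $B_a=[a\ell,(a+1)\ell)$. A path from 0 to $N$ with $k$ long jumps consists of $k+1$ pieces. Say that piece $i$, for $0\le i\le k$, starts in $B_{a_i}$ and ends in $B_{a_i+d_i}$. Then $a_0=0$, and $j_i=a_i-a_{i-1}-d_{i-1}\ge2$ for $i\ge1$.

Let $Z_I$ be the contribution to $Z_N$ of the paths with given data $I=(k,(d_i),(j_i))$. Let $g$ be the product of the $g_n$ over all sites $n\ge1$ of the blocks $B_{a_i},\dots,B_{a_i+d_i}$, $0\le i\le k$. These blocks contain every contact. The sum of $K(x'-x)$ over $x\in B_a$ and $x'\in B_{a+j}$ is at most $r_{j-1}+r_j$. Therefore

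$$\mathbb E[gZ_I]\le\prod_{i=0}^ke^{-\gamma_2(d_i-1)}\prod_{i=1}^k(r_{j_i-1}+r_{j_i}).$$

Hölder's inequality gives $\mathbb EZ_I^\theta\le(\mathbb E[gZ_I])^\theta(\mathbb Eg^{-\theta/(1-\theta)})^{1-\theta}$. Using $Z_N^\theta\le\sum_IZ_I^\theta$, we obtain

$$\mathbb EZ_N^\theta\le\sum_{k\ge0}\Sigma_1^{k+1}\Sigma_2^k,$$

where

$$\Sigma_1=\sum_{d\ge0}e^{\theta(\gamma_1+o(1))(d+1)-\theta\gamma_2(d-1)},\qquad\Sigma_2=2\sum_jr_j^\theta.$$

As $\beta\to0$, $\Sigma_1$ stays bounded, and $\Sigma_2\to0$ by (4.2). So (2.2) gives $\Gamma\le\lambda-c\beta^2$ for small $\beta$ in our sequence. Letting $\theta\to\theta_0$ in the two bounds completes the proof. $\square$

**5. Proofs of Theorems 1.4 and 1.5.** By Corollary 3.4 we may assume $\theta_*<1$. In this section $Z_n$ without an argument means $Z_n(-\lambda)$, so that $Z_n\le M_n$.

Write $H$ for Shannon entropy. Since $\theta_*<1$, we have $E[\log^2K(\tau_1)]<\infty$, and in particular $H(\tau_1)<\infty$. Moreover,

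$$H(\tau_k)=o(k).\tag{5.1}$$

Indeed, $\tau_k$ is determined by the numbers of increments equal to $1,2,\dots$. The $n$th of these numbers has entropy at most $\min\{\log(k+1),kH_n\}$, where $H_n$ is the entropy of a Bernoulli variable of mean $K(n)$. Since $\sum_nH_n<\infty$, dominated convergence gives (5.1).

Define the size-biased law $\tilde{\mathbb P}_k$ as follows. Sample $\tau_1,\dots,\tau_k$ from $P$. Then sample the $V_i$ independently, with their law tilted by $\xi_i$ at these $k$ sites and unchanged elsewhere.

For $n\le k$, the restriction of $\tilde{\mathbb P}_k$ to $\mathcal F_n$ has density $M_n$. The pair $(V,\tau_k)$ has density $w_k(x)/P(\tau_k=x)$ with respect to its law under $\mathbb P\otimes P$. Hence $\mathcal E_k=\tilde{\mathbb E}_k\log w_k(\tau_k)$, and

$$\mathcal E_k+H(\tau_k)\ \text{ is the relative entropy of these two laws of }(V,\tau_k).\tag{5.2}$$

Since $z\log z\ge-1$, we also have

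$$\tilde{\mathbb E}_k(\log w_k(\tau_k))^-\le H(\tau_k)+1.\tag{5.3}$$

We first prove the entropy criterion. The following lemma uses the standard tensorization argument from hypercontractivity.

LEMMA 5.1. *For every $\varepsilon>0$ there is $\theta\in(0,1)$ such that $\|Z_n(h-\varepsilon)\|_\theta\le\|Z_n(h)\|_0$ for all $n$ and $h$.*

PROOF. We first find $\theta$ such that

$$\|1-t+te^{-\varepsilon}\xi_1\|_\theta\le\|1-t+t\xi_1\|_0\qquad(0\le t\le1).\tag{5.4}$$

The left side is at most $1-t(1-e^{-\varepsilon})$, and the right side is $1+o(t)$ as $t\to0$. So (5.4) holds on some interval $[0,t_0]$ for all $\theta\le1$. On $[t_0,1]$ both sides are continuous, since $\mathbb E|\log\xi_1|<\infty$. As $\theta\downarrow0$, the left side decreases to a limit strictly below the right side. Compactness gives (5.4).

Now let $f$ be a polynomial in $\xi_1,\dots,\xi_n$ with nonnegative coefficients, of degree at most one in each variable. Write $\xi'=(\xi_1,\dots,\xi_{n-1})$, and let a second subscript show which variables are integrated. By (5.4), superadditivity of $\|\cdot\|_0$, and induction on $n$,

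$$\|f(e^{-\varepsilon}\xi)\|_\theta\le\big\|\,\|f(e^{-\varepsilon}\xi',\xi_n)\|_{0,\xi_n}\big\|_{\theta,\xi'}\le\big\|\,\|f(e^{-\varepsilon}\xi',\xi_n)\|_{\theta,\xi'}\big\|_{0,\xi_n}\le\|f(\xi)\|_0.$$

Apply this to $f=Z_n(h)$. $\square$

PROPOSITION 5.2. *We have $\Gamma<\lambda$ if and only if $\mathcal E_k>0$ for some $k$. If $M_\infty>0$ a.s., then $\Gamma=\lambda$.*

PROOF. Following [10], put $\phi_k(\theta)=\sum_x\mathbb Ew_k(x)^\theta$ for $\theta\in(\theta_*,1]$. The identity $w_{k+l}(x)=\sum_yw_k(y)w_l^{(y)}(x-y)$ gives $\phi_{k+l}\le\phi_k\phi_l$. In particular, $\phi_k(\theta)\le(\sum_nK(n)^\theta)^k<\infty$. By monotone convergence,

$$\mathcal E_k=\lim_{\theta\uparrow1}\frac{1-\phi_k(\theta)}{1-\theta}.\tag{5.5}$$

Suppose $\mathcal E_k>0$. Then $\phi_k(\theta)<1$ for some $\theta$, so $\phi_j(\theta)$ decays exponentially in $j$. For small $\varepsilon>0$,

$$\sum_{n\ge1}\mathbb EZ_n(-\lambda+\varepsilon)^\theta\le\sum_je^{\varepsilon\theta j}\phi_j(\theta)<\infty.$$

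By (2.2), $\Gamma\le\lambda-\varepsilon$.

Suppose instead that $\mathcal E_k\le0$ for all $k$. Fix $\varepsilon>0$, take $\theta$ from Lemma 5.1, and write $H'=H(\tau_k)+1$. By (5.3), $\tilde{\mathbb E}_k(\log w_k(\tau_k))^+\le H'$. The set $B=\{x:P(\tau_k=x)\ge e^{-4H'}\}$ has at most $e^{4H'}$ points. By Markov's inequality, with $\tilde{\mathbb P}_k$-probability at least $1/2$ we have both $\tau_k\in B$ and $\log w_k(\tau_k)\le4H'$. Thus

$$\sum_{x\in B}\mathbb Ew_k(x)^\theta=\tilde{\mathbb E}_k\big[w_k(\tau_k)^{\theta-1};\tau_k\in B\big]\ge\tfrac12e^{-4H'}.$$

Some $x$ therefore satisfies $\mathbb EZ_x(-\lambda+\varepsilon)^\theta\ge\frac12e^{\theta\varepsilon k-8H'}$. By (5.1), this exceeds 1 for large $k$. Lemma 5.1 gives $F(-\lambda+2\varepsilon)>0$. Hence $\Gamma=\lambda$.

Finally, Fatou's lemma gives $M_\infty\ge\sum_xw_k(x)M_\infty^{(x)}$. The two sides have the same mean, so they are equal a.s. Therefore $\mathbb EM_\infty^\theta\le\phi_k(\theta)\,\mathbb EM_\infty^\theta$. If $M_\infty>0$, this forces $\phi_k(\theta)\ge1$, and (5.5) gives $\mathcal E_k\le0$. $\square$

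The next proposition is the main step toward the converse. It shows that if the martingale loses mass, then the pinned partition function $Z_n$ must take large values.

PROPOSITION 5.3. *Suppose $\chi D>1$ and $\mathbb EM_\infty<1$. Let $T_v=\inf\{n\ge1:Z_n>v\}$. Then*

$$\inf_{v\ge1}\mathbb E[Z_{T_v};T_v<\infty]>0.\tag{5.6}$$

PROOF. Put $\chi_b=\operatorname{Var}(\xi_1\wedge b)$ and $D_L=\sum_{j=1}^LU(j)^2$. Choose $b\ge1$ and $L$ with $\chi_bD_L>1$. Fix $v\ge1$, and write $T=T_v$ and $\varepsilon=\mathbb E[Z_T;T<\infty]$. Then $\varepsilon\le1$ and $\mathbb P(T<\infty)\le\varepsilon/v$.

The variable $Y_n=\sum_{i<n}Z_iK(n-i)$ is $\mathcal F_{n-1}$-measurable. We have $Z_n=\xi_nY_n$ and $M_n-M_{n-1}=Z_n-Y_n$. Also, $Y_n\le v$ for $n\le T$. For $n\ge1$ define

$$a_n=\mathbf 1_{\{n\le T\}}\mathbb E[(Z_n-bv)^+\mid\mathcal F_{n-1}],\qquad d_n=\mathbf 1_{\{n\le T\}}\big((Z_n\wedge bv)-Y_n\big)+a_n,$$

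and set both equal to 0 for $n\le0$. The $d_n$ are bounded martingale differences, and

$$0\le a_n\le v,\qquad\sum_n\mathbb Ea_n\le\varepsilon,\qquad\mathbb Ed_n^2\ge\chi_b\,\mathbb E[Y_n^2;n\le T].\tag{5.7}$$

The last inequality holds because $bv/Y_n\ge b$ for $n\le T$, and $\chi_b$ is nondecreasing in $b$.

We claim that $Q:=\sum_n\mathbb Ed_n^2\le Cv\varepsilon$, with $C$ independent of $v$. Define a stopped system by

$$\hat Z_0=1,\qquad\hat Y_n=\sum_{i<n}\hat Z_iK(n-i),\qquad\hat Z_n=\hat Y_n+d_n-a_n.$$

Then $\hat Y_n=Y_n$ for $n\le T$, $\hat Z_T=Z_T\wedge bv$, and $\hat Z_n=\hat Y_n$ for $n>T$. In particular, $0\le\hat Y_n\le bv$ for all $n$. Solving the renewal equation gives

$$\hat Y_n=U(n)+\sum_{j\ge1}U(j)(d_{n-j}-a_{n-j}).$$

Put $N_n=\sum_{j=1}^LU(j)d_{n-j}$ and $R_n=\sum_{j=1}^LU(j)a_{n-j}\le Lv$. Then $\hat Y_n+R_n-N_n$ is $\mathcal F_{n-L-1}$-measurable, where $\mathcal F_i$ is trivial for $i\le0$. So is the event $\{n\le T+L\}$, and $N_n$ vanishes off that event. By orthogonality,

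$$\begin{aligned}
\sum_{j=1}^LU(j)^2\,\mathbb Ed_{n-j}^2=\mathbb EN_n^2&\le\mathbb E[(\hat Y_n+R_n)^2;n\le T+L]\\
&\le\mathbb E[\hat Y_n^2;n\le T+L]+(2b+L)v\,\mathbb ER_n.
\end{aligned}\tag{5.8}$$

Let $Q_m=\sum_{n\le m}\mathbb Ed_n^2$. Summing (5.8) over $n\le m+L$ and using (5.7), we get

$$D_LQ_m\le Q_m/\chi_b+Lb^2v^2+(2b+L)Lv\varepsilon.$$

Since $D_L>1/\chi_b$, this shows that $Q<\infty$. We may now sum (5.8) over all $n$, which gives

$$D_LQ\le Q/\chi_b+Lb^2v^2\,\mathbb P(T<\infty)+(2b+L)Lv\varepsilon.$$

The claim follows.

To finish, observe that

$$M_{T\wedge n}=1+\sum_{i\le n}(d_i-a_i)+(Z_T-bv)^+\mathbf 1_{\{T\le n\}},$$

and the right side converges in $L^1$. Thus $1=\mathbb E[M_\infty;T=\infty]+\mathbb E[M_T;T<\infty]$. By the Cauchy–Schwarz inequality,

$$1-\mathbb EM_\infty\le\mathbb E[M_T;T<\infty]\le\mathbb P(T<\infty)+\sqrt{Q\,\mathbb P(T<\infty)}+\varepsilon\le(2+\sqrt C)\,\varepsilon.\qquad\square$$

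LEMMA 5.4. *If (1.4) holds, then $\liminf_kH(\tau_k)/\log k<\infty$.*

PROOF. Let $\tau'$ be an independent copy of $\tau$, and put $p_k(x)=P(\tau_k-\tau'_k=x)$. Take a large $k$ as in (1.4), so that $p_k(0)\ge k^{-2A}$. Let $l=\lfloor k^{1/4}\rfloor$.

The number $p_k(0)$ is the average over the circle of $|\hat K|^{2k}$, where $\hat K$ is the characteristic function of $K$. Jensen's inequality therefore gives $p_{k+l}(0)\ge p_k(0)^{1+l/k}$. Also $p_k(x)\le p_k(0)$ and $Ep_k(\tau_l-\tau'_l)=p_{k+l}(0)$. By Markov's inequality,

$$P\big(p_k(\tau_l-\tau_l')<p_k(0)/2\big)\le2\big(1-p_k(0)^{l/k}\big)\le4Alk^{-1}\log k=:\delta.$$

The set $\{x:p_k(x)\ge p_k(0)/2\}$ has at most $2k^{2A}$ points. Conditioning on $\tau_l'$, we find a translate $B$ of it with $P(\tau_l\notin B)\le\delta$.

The points of $B$ contribute at most $\log|B|+1$ to $H(\tau_l)$. At $x=\tau_l$ we have

$$-\log P(\tau_l=x)\le-\sum_{j\le l}\log K(\tau_j-\tau_{j-1}),$$

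and the right side has $L^2$ norm at most $Cl$. So the remaining points contribute at most $Cl\sqrt\delta=o(1)$. Thus $H(\tau_l)=O(\log l)$. $\square$

We now amplify (5.6) under the size-biased law, using the method of [14, 15].

PROPOSITION 5.5. *If (1.4) and (5.6) hold, then $\mathcal E_k>0$ for some $k$.*

PROOF. By Lemma 5.4, there are $A\ge1$ and arbitrarily large $k$ with $H(\tau_k)\le A\log k$. Put $\delta=1/(12A+8)$. Using (5.6), fix $v>1$ and then $m$ such that $\mathbb E[Z_{T_v};T_v\le m]\ge v^{-\delta}$. For a large $k$ as above, define

$$s=\Big\lfloor\frac{\log k}{2\delta\log v}\Big\rfloor,\qquad\mathcal G=\Big\{\max_{n\le sm}Z_n>v^s\Big\}.$$

Doob's inequality gives $\mathbb P(\mathcal G)\le v^{-s}\le vk^{-6A-4}$.

Iterate the stopping time $T_v$ a total of $s$ times. Let $S$ be the resulting time, and let $\mathcal H\subset\mathcal G$ be the event that every iteration takes at most $m$ steps. By optional stopping and supermultiplicativity,

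$$p:=\mathbb E[M_{sm};\mathcal G]\ge\mathbb E[Z_S;\mathcal H]\ge v^{-\delta s}\ge k^{-1/2}.$$

Let $J=\lfloor k/(sm)\rfloor$, so that $Jp\to\infty$. For $0\le j<J$, let $\mathcal G_j$ be the event that the disorder shifted by $\tau_{jsm}$ lies in $\mathcal G$. This event depends only on the disorder in $(\tau_{jsm},\tau_{(j+1)sm}]$. Under $\tilde{\mathbb P}_k$, the $\mathcal G_j$ are therefore independent and have probability $p$. Moreover, $\mathcal G_j$ is independent of $\tau_{jsm}$.

Put

$$B=\{x:P(\tau_i=x)\ge k^{-4A}\text{ for some }0\le i\le k\}.$$

Then $|B|\le2k^{4A+1}$. Since $H(\tau_i)\le H(\tau_k)$ for $i\le k$, Markov's inequality gives $P(\tau_i\notin B)\le1/4$.

With $\tilde{\mathbb P}_k$-probability tending to 1, at least $3Jp/4$ of the $\mathcal G_j$ occur. The number that occur with $\tau_{jsm}\notin B$ has mean at most $Jp/4$. It is therefore below $3Jp/4$ with probability at least $2/3$. So, for large $k$, the event $\mathcal A$ that the disorder shifted by some $x\in B$ lies in $\mathcal G$ satisfies

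$$\tilde{\mathbb P}_k(\mathcal A)\ge\tfrac12,\qquad\mathbb P(\mathcal A)\le|B|\,\mathbb P(\mathcal G)\le2vk^{-2A-3}.$$

By (5.2) and the entropy inequality,

$$\mathcal E_k+H(\tau_k)\ge\tfrac12\log\frac1{\mathbb P(\mathcal A)}-\log2\ge\big(A+\tfrac32\big)\log k-O(1).$$

Hence $\mathcal E_k>0$ for large $k$ in our sequence. $\square$

The second conclusion of our last lemma is noted in [16] for regularly varying $K$. Its analog for directed polymers is proved in [15].

LEMMA 5.6. *If $D=\infty$, then (1.4) holds and $\mathbb EM_\infty<1$.*

PROOF. We have

$$\infty=\|U\|_{\ell^2}\le\sum_{k\ge0}\|K^{*k}\|_{\ell^2}\le\sum_{k\ge0}\max_xP(\tau_k=x)^{1/2}.$$

This gives (1.4) with $A=3$.

Let $f_i=\mathbf 1_{\{V_i>0\}}-\mathbb P(V_1>0)$ and $b=\mathbb E[\xi_1f_1]>0$. With $D_n=\sum_{i=1}^nU(i)^2$, put

$$S=\sum_{i=1}^nU(i)f_i,\qquad R=\sum_{i=1}^nU(i)\mathbf 1_{\{i\in\tau\}}.$$

Then $ER=D_n$. By the Cauchy–Schwarz inequality,

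$$ER^2\le2\sum_{1\le i\le j\le n}U(i)^2U(j)U(j-i)\le2D_n(D_n+1).$$

The Paley–Zygmund inequality gives $P(R\ge D_n/2)\ge1/9$ for large $n$.

Under $\mathbb P$, the variable $S$ has mean 0 and variance at most $D_n$. Under $\tilde{\mathbb P}_n$, given $\tau$, it has mean $bR$ and variance at most $D_n$. By Chebyshev's inequality, the events $\mathcal A_n=\{S\ge bD_n/4\}$ satisfy $\mathbb P(\mathcal A_n)\to0$ and $\mathbb E[M_n;\mathcal A_n]\ge1/10$ for large $n$. So $(M_n)$ is not uniformly integrable, and $\mathbb EM_\infty<1$. $\square$

PROOF OF THEOREM 1.4. The case $\theta_*=1$ is Corollary 3.4, so let $\theta_*<1$. If $\chi D<1$, then

$$\mathbb EM_n^2=E(1+\chi)^{|\tau\cap\tau'\cap[1,n]|}\le\sum_{j\ge0}(\chi D)^j<\infty.$$

Hence $M_\infty>0$, and $\Gamma=\lambda$ by Proposition 5.2.

Suppose $\chi D=1$. The function $\log(1+\chi(\beta))=\lambda(2\beta)-2\lambda(\beta)$ is strictly increasing where finite. So for every $\beta'<\beta$ we have $\Gamma(\beta)\ge\Gamma(\beta')=\lambda(\beta')$. Letting $\beta'\uparrow\beta$ proves (i).

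For (ii), apply Lemma 5.6 and then Propositions 5.3, 5.5 and 5.2. $\square$

PROOF OF THEOREM 1.5. Part (i) follows from Corollary 3.4 and Proposition 5.2. In (ii), the two conditions are necessary by Theorem 1.4(i) and Proposition 5.2. They are sufficient by Propositions 5.3, 5.5 and 5.2. $\square$

**6. Two examples.** Any aperiodic law $K$ with no exponential moment arises in our setting. Take the chain on $\{0,1,\dots\}$ that moves from $n$ to 0 with probability $K(n+1)/P(\tau_1>n)$, and otherwise to $n+1$.

EXAMPLE 6.1. For $i\ge1$, let $m_i=2^{i^2}$ and $\ell_i=2^{m_i}$. Put

$$K(j\ell_i)=2^{-i}m_i^{-2}\ell_i^{-1}\qquad(1\le j\le m_i),$$

and place the remaining mass at 1. Then $\mu<\infty$. For $\theta<1/2$,

$$\sum_jr_j(\ell_i)^\theta\ge2^{-i}m_i^{1-2\theta}\to\infty,$$

so $\theta(\ell_i)\to1/2$. On the other hand, for every $\theta\in(0,1)$,

$$\sum_jr_j(\ell_i^2)^\theta\le\sum_{k>i}m_k\ell_k^{-\theta/2}\to0,$$

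so $\theta(\ell_i^2)\to0$. The bracket in (1.3) thus has both $1-1/(2\mu)$ and $1-1/\mu$ as limit points.

EXAMPLE 6.2. We construct $K$ with $D=\infty$ and $\theta_*=1$. A similar example for directed polymers appears in [15]. Let

$$K=\sum_{i\ge1}(\varepsilon_i-\varepsilon_{i+1})\nu_i,$$

where $\varepsilon_1=1$ and $\nu_i$ is uniform on $\{1,\dots,\lceil\varepsilon_i^{-i}\rceil\}$.

Suppose $\varepsilon_1,\dots,\varepsilon_i$ have been chosen. Setting $\varepsilon_{i+1}=0$ would give a law of finite mean, for which some partial sum of $\sum_nU(n)^2$ exceeds $i$. That partial sum is continuous in total variation. We can therefore choose $\varepsilon_{i+1}\in(0,\varepsilon_i/2]$ so small that it exceeds $i$ whatever the later choices are. Then $D=\infty$. For $\theta<1$,

$$\sum_nK(n)^\theta\ge(\varepsilon_i/2)^\theta\varepsilon_i^{-i(1-\theta)}\to\infty,$$

so $\theta_*=1$. Two copies of this renewal meet infinitely often, yet $u_c^q(\beta)=u_c^a(\beta)$ whenever $\lambda(\beta)<\infty$.
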